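\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\hf}{\tfrac12}
\newcommand{\sym}{\operatorname{sym}}

\title{A mixed moment of standard and triple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be distinct newforms of weight two and prime level $q$. Assuming the generalized Riemann hypothesis, we prove an asymptotic formula for the harmonic average of
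\[
L(\hf,h)L(\hf,f\times g\times h)
\]
over the newforms $h$ of weight two and level $pq$, as the prime $p$ tends to infinity. In particular, the two central values are simultaneously nonzero for many $h$. This is a cuspidal analogue of the fifth moment of modular $L$-functions. Its main term contains no logarithm, so sharp moment bounds alone cannot isolate it. The missing saving comes from the vanishing of critical multiplicative chaos.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $q$ and two distinct newforms $f,g$ of weight $2$ on $\Gamma_0(q)$. We study the mixed moment
\begin{equation}\label{eq:moment}
\mathcal M(p)=\sum_h\omega_h\,L(\hf,h)L(\hf,f\times g\times h).
\end{equation}
Here $p$ is a large prime, $h$ runs over the newforms of weight $2$ on $\Gamma_0(pq)$, and $\omega_h=1/(4\pi\|h\|^2)$ is the harmonic weight. The family has about $p$ members and the product has degree ten and conductor about $p^5$. The recipe of Conrey, Farmer, Keating, Rubinstein, and Snaith \cite{CFKRS} predicts that $\mathcal M(p)$ tends to a positive constant.

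If $f$ and $g$ are replaced by Eisenstein series, then \eqref{eq:moment} becomes the fifth moment of $L(\hf,h)$. K{\i}ral and Young \cite{KY} and Blomer and Khan \cite{BK} bounded this moment within a factor $p^\ve$ of its expected size, assuming the Ramanujan conjecture. For cuspidal data, Khan \cite{Khan} proved simultaneous nonvanishing of $GL(3)\times GL(2)$ and $GL(2)$ central values, where the conductor is about $p^4$. Zacharias \cite{Zach} found a reciprocity law for the twisted first moment of the triple product. Even under the Ramanujan conjecture, such laws only handle twists of length $p^{1/2-\ve}$, just short of the length of $L(\hf,h)$.

Soundararajan and Young \cite{SY} showed how to close a gap of this kind on the generalized Riemann hypothesis (GRH), and Li \cite{Li} removed that hypothesis in their problem. These arguments bound the missing range by a smaller power of the logarithm than the one in the main term. For \eqref{eq:moment} no logarithm is available. The same obstruction arises for quadratic twists of two distinct forms; see \cite{Mixed}. To our knowledge, no positive lower bound for $\mathcal M(p)$ has been published, even on GRH. We obtain the predicted asymptotic.

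Write $\lam_f(n)$ for the normalized Hecke eigenvalues, and put
\[
\kappa=q\lam_f(q)\lam_g(q)\in\{\pm1\},\qquad \lam_f^*(\ell^k)=\lam_f(\ell^k)-\lam_f(\ell^{k-2})/\ell
\]
for primes $\ell\ne q$, where $\lam_f(\ell^{-1})=0$.

\begin{theorem}\label{thm:main}
Assume GRH. There is a constant $c(f,g)>0$ such that, as $p\to\infty$ through the primes,
\[
\sum_h\omega_hL(\hf,f\times g\times h)\longrightarrow c(f,g)
\qquad\text{and}\qquad
\mathcal M(p)\longrightarrow \mathfrak a\,c(f,g),
\]
where
\[
\mathfrak a=\Big(1-\frac\kappa q\Big)^{-1}\prod_{\ell\ne q}\Big(1-\frac1{\ell^2}\Big)^{-1}\Big(1+\frac{\ell}{\ell+1}\sum_{k\ge1}\frac{\lam_f^*(\ell^k)\lam_g^*(\ell^k)}{\ell^k}\Big)>0 .
\]
\end{theorem}

On GRH both central values are $O_\ve(p^\ve)$, and $\omega_h\ll_\ve p^{-1+\ve}$. Hence we have the following.

\begin{cor}
Assume GRH and let $\ve>0$. For every sufficiently large prime $p$, at least $p^{1-\ve}$ newforms $h$ of weight $2$ and level $pq$ satisfy $L(\hf,h)L(\hf,f\times g\times h)\ne0$.
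\end{cor}

\begin{rmk}
We use GRH for the $L$-functions of $h$, $f\times g\times h$, $f\times g$, $\sym^2f$, $\sym^2g$, and $\sym^2f\times\sym^2g$. The first limit in Theorem \ref{thm:main} is unconditional and follows from known methods. The second is the new result, and we do not obtain a rate for it. Implied constants may depend on $f$ and $g$.
\end{rmk}

We split $L(\hf,h)$ into a sum of length $p^{1/2-\theta}$ and a smooth window supported essentially on $[p^{1/2-3\theta},p^{1/2+\theta}]$. The short sum is treated by the symmetry of a fourfold period, as in Michel and Venkatesh \cite{MV} and Zacharias \cite{Zach}. Working with supersingular elliptic curves makes this step elementary and avoids any unproved case of the Ramanujan conjecture.

To treat the window, we majorize the triple product by short Euler products following Soundararajan \cite{Sound} and Harper \cite{Harper}. We replace these by truncated exponentials as in Heap, Radziwi{\l}{\l}, and Soundararajan \cite{HRS}. For products of several shifted factors, this combination and the resulting sums of $\cos(t\log\ell)/\ell$ appear in work of Curran \cite{Curran}. It leads to a bound $O(1)$ for the window, however small $\theta$ is. The further saving comes from Harper's phenomenon of better than square root cancellation \cite{HarperLow,HarperTyp}: the mean square of the window is carried by a rare event. We show that this persists after weighting by the triple product, because $\lam_f(\ell)\lam_g(\ell)$ has no correlation with $\ell^{it}$.

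\section{Preliminary tools and notation}\label{sec:tools}

Let $\F$ be the set of $h$ in \eqref{eq:moment} with $\sqrt q\,\lam_h(q)=\kappa$. For the other $h$, the triple product has root number $-1$ and vanishes at the centre; see \cite{GK,Prasad}. We write $\langle\Phi\rangle=\sum_{h\in\F}\omega_h\Phi(h)$.

Except in Section \ref{sec:short}, the letter $\ell$ denotes a prime with $\ell<p$ and $\ell\neq q$. Set
\[
\theta_j=10^{-12}e^{-j},\qquad x_j=p^{\theta_j},\qquad K_j=\theta_j^{-3/4}\qquad(0\le j\le J),
\]
where $J$ is the least index with $x_J\le\log p$. Thus $x_J>(\log p)^{1/3}$. Let $I_j=(x_{j+1},x_j]$ for $j<J$, and let $I_J=[2,x_J]$. We fix a positive integer $a$, which will tend to infinity after $p$, and put
\[
y=x_a,\qquad H=\log y,\qquad y_j=\min(x_j,y).
\]
We take $p$ large in terms of $a$. Implied constants are independent of $a$ and $j$ unless indicated, and $C$ denotes a constant of this kind.

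Define
\[
b(\ell)=\lam_f(\ell)\lam_g(\ell),\qquad b_2(\ell)=(\lam_f(\ell^2)-1)(\lam_g(\ell^2)-1),
\]
and let $w_j(n)=n^{-1/\log x_j}\max(0,1-\log n/\log x_j)$. Since $f$ and $g$ have prime level, neither has complex multiplication and they are not twists of one another. The last four $L$-functions in the remark above are therefore entire (see \cite{Ram}). On GRH, the sums of $b(\ell)$, $\lam_f(\ell^2)$, $\lam_g(\ell^2)$, and $\lam_f(\ell^2)\lam_g(\ell^2)$ over $\ell\le u$ are then $O(u^{2/3})$. Partial summation gives
\begin{gather}
\sum_\ell\frac{w_j(\ell)^2b(\ell)^2}{\ell}=\log\log x_j+O(1),\qquad
\sum_\ell\frac{w_j(\ell^2)b_2(\ell)}{\ell}=\log\log x_j+O(1),\label{eq:var}\\
\sum_{u<\ell\le u'}\frac{w_j(\ell)b(\ell)}{\ell^{1+it}}\ll\min\big(\log(2+|t|),(1+|t|)u^{-1/3}\big)\qquad(u\ge1).\label{eq:cancel}
\end{gather}

Let $X_\ell\in[-2,2]$ be independent Sato--Tate random variables. Define $X(n)$ from them by the Hecke relations, so that $X(\ell)=X_\ell$, $X(\ell^2)=X_\ell^2-1$, and the $X(n)$ are orthonormal. A function of the $X_\ell$ is also viewed as a function of $h$, by substituting $X_\ell=\lam_h(\ell)$. Put
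\[
P_{j,\ell}=\frac{w_j(\ell)b(\ell)X(\ell)}{\sqrt\ell}+\frac{w_j(\ell^2)b_2(\ell)X(\ell^2)}{2\ell}.
\]

\begin{lemma}\label{lem:chandee}
For $h\in\F$ and $0\le j\le J$,
\[
|L(\hf,f\times g\times h)|\le e^{C/\theta_j}(\log x_j)^{-1/2}\exp\Big(\sum_\ell P_{j,\ell}\Big).
\]
\end{lemma}

\begin{proof}
Chandee's form \cite[Theorem 2.1]{Chandee} of Soundararajan's inequality states that, for an entire $L$-function of bounded degree satisfying GRH, with $\log L(s)=\sum c(n)n^{-s}$ and analytic conductor $\mathcal C$,
\[
\log|L(\hf)|\le\operatorname{Re}\sum_{n\le x_j}\frac{c(n)w_j(n)}{\sqrt n}+O\Big(1+\frac{\log\mathcal C}{\log x_j}\Big).
\]
Here $\mathcal C\asymp p^4$, $c(\ell)=b(\ell)\lam_h(\ell)$, and $c(\ell^2)=\frac12b_2(\ell)(\lam_h(\ell^2)-1)$. The remaining prime powers contribute $O(1)$. Now use \eqref{eq:var}.
\end{proof}

For $\Phi=\sum c(n)X(n)$, with $n$ composed of the primes $\ell$, let $\|\Phi\|_*=\sum|c(n)|d(n)\sqrt n$, where $d$ is the divisor function. The Hecke relations show that this norm is submultiplicative.

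\begin{lemma}\label{lem:petersson}
If $\Phi\ge0$ for all values of the $X_\ell$, then $\langle\Phi\rangle\le\E\Phi+O(p^{-3/2}\|\Phi\|_*)$.
\end{lemma}

\begin{proof}
Extend $\F$ to an orthogonal basis of $S_2(\Gamma_0(pq))$ consisting of eigenforms away from $pq$. By positivity we may sum over the whole basis. By Petersson's formula \cite[Chapter 14]{IK}, the harmonic average of $\lam(n)$ for $(n,pq)=1$ is
\[
1_{n=1}-2\pi\sum_{pq\mid c}\frac{S(n,1;c)}{c}J_1\Big(\frac{4\pi\sqrt n}{c}\Big).
\]
Weil's bound and $J_1(u)\ll u$ show that this is $1_{n=1}+O(\sqrt n\,p^{-3/2})$.
\end{proof}

For $j\le i\le J$ define
\[
Q^\pm_{j,i}=\sum_{\ell\in I_i}\Big(P_{j,\ell}\pm1_{\ell\le y}\frac{X_\ell}{\sqrt\ell}\Big),\qquad Q_j^\pm=\sum_{i=j}^JQ^\pm_{j,i}.
\]
The good sets are
\[
\G_j=\{h\in\F:|Q^\pm_{k,i}|\le K_i\text{ for both signs, all }i\ge j,\text{ and all }k\le i\}.
\]
Since $Q^\pm_{k,J}\ll(\log p)^{1/2}=o(K_J)$, we have $\G_J=\F$. Thus $\F$ is the disjoint union of $\B_0=\G_0$ and the bad sets $\B_j=\G_j\setminus\G_{j-1}$, $1\le j\le J$. Finally, put
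\begin{equation}\label{eq:N}
N_j^\pm=\prod_{i=j}^J\Big(e^{Q^\pm_{j,i}}+e^{-K_i}\big(e^{3Q^\pm_{j,i}}+e^{-3Q^\pm_{j,i}}\big)\Big).
\end{equation}

\begin{lemma}\label{lem:transfer}
If $\Phi\ge0$ for all values of the $X_\ell$ and $\|\Phi\|_*\le p^{5/4}$, then
\[
\big\langle1_{\G_j}e^{Q_j^\pm}\Phi\big\rangle\ll\E[N_j^\pm\Phi]+p^{-1/5}.
\]
\end{lemma}

\begin{proof}
Let $n_i=2\lceil3K_i\rceil$ and $e_i(u)=\sum_{k\le n_i}u^k/k!$. This polynomial is positive on $\R$ because $n_i$ is even, and $|e_i(u)-e^u|\le3^{-n_i}e^{3|u|}$. Hence
\[
(1-e^{-K_i})e^u1_{|u|\le K_i}\le e_i(u)\le e^u+e^{-K_i}(e^{3u}+e^{-3u})\qquad(u\in\R).
\]
Also $\|Q^\pm_{j,i}\|_*\le x_i$, so $\prod_ie_i(Q^\pm_{j,i})$ has norm at most $\prod_ix_i^{7K_i}\le p^{1/25}$. Apply Lemma \ref{lem:petersson} to its product with $\Phi$.
\end{proof}

We will also need polynomial majorants for events. A similar device is used in \cite{HarperTyp}.

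\begin{lemma}\label{lem:poly}
Let $\A,\A'\subset\R^d$ be open or closed sets with $\A+[-1,1]^d\subset\A'$. Consider a family of Gaussian measures $\gamma$ on $\R^d$ with bounded means and covariances. For every $\ve\in(0,1)$ there is a polynomial $\Pi\ge1_\A$ such that $\int\Pi\,d\gamma\le\gamma(\A')+\ve$ for all $\gamma$ in the family.
\end{lemma}

\begin{proof}
Choose a probability density with compactly supported Fourier transform and with mass at least $1-\ve/4$ on $[-\hf,\hf]^d$. Convolve it with the indicator of $\A+[-\hf,\hf]^d$ and add $\ve/4$. The result $Y$ satisfies $1_\A\le Y\le1_{\A'}+\ve/2$.

By Bernstein's inequality, the Taylor polynomial of $Y$ of degree $2n-1$ differs from $Y(u)$ by at most $r_n(u)=2(C_Y|u|)^{2n}/(2n)!$. Let $\Pi$ be that polynomial plus $r_n$. Then $Y\le\Pi\le Y+2r_n$, and $\int r_n\,d\gamma\to0$ uniformly as $n\to\infty$.
\end{proof}

We now split $L(\hf,h)$. Let $\eta_h$ be its root number and let $M=\sqrt{pq}/2\pi$. For every real $u$, the functional equation gives
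\[
L(\hf,h)=\sum_m\frac{\lam_h(m)}{\sqrt m}\big(e^{-me^{-u}/M}+\eta_he^{-me^u/M}\big).
\]
Fix an even, nonnegative $\phi\in C_c^\infty(-1,1)$ of integral one, and put
\[
V(m)=\int\phi(u)\exp(-me^{Hu}/M)\,du,\qquad v(m)=V(m)-V(me^{2H}).
\]
Averaging the preceding identity, we obtain
\begin{equation}\label{eq:split}
L(\hf,h)=(1+\eta_h)(S+W)+O(p^{-10})\qquad(h\in\F),
\end{equation}
where
\[
S=\sum_m\frac{X(m)}{\sqrt m}V(me^{2H}),\qquad W=\sum_m\frac{X(m)}{\sqrt m}v(m).
\]
In these sums $m$ is composed of primes less than $p$, and we extend $X$ multiplicatively by $X(q^k)=(\kappa/\sqrt q)^k$. Note that $\|W\|_*\ll Me^H\log p$.

Section \ref{sec:short} evaluates the contribution of $S$. In Sections \ref{sec:bad} and \ref{sec:good} we prove that
\begin{equation}\label{eq:goal}
\lim_{a\to\infty}\limsup_{p\to\infty}\big\langle|L(\hf,f\times g\times h)\,W|\big\rangle=0.
\end{equation}

\section{The short sum}\label{sec:short}

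For $(m,q)=1$, let $\X_m$ be the set of isomorphism classes of pairs $(E,D)$, where $E$ is a supersingular elliptic curve over $\overline{\mathbb F}_q$ and $D$ is a cyclic subgroup of order $m$. There are $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)$ such subgroups. We make $\X_m$ a probability space by choosing $E$ with weight proportional to $1/|\operatorname{Aut}E|$ and then $D$ uniformly. For $(n,mq)=1$, the Hecke operator $T_n$ sums over quotients by subgroups of order $n$. Write $T_n^*$ for the sum over cyclic subgroups, so that $T_n=\sum_{d^2\mid n}T^*_{n/d^2}$.

We use the following standard consequences of the Deuring and Jacquet--Langlands correspondences and the Eichler--Shimura bound.
\begin{itemize}
\item If $p\nmid mq$, then $T_p$ has norm at most $2\sqrt p$ on functions of mean zero on $\X_m$.
\item $L^2(\X_1)$ has an orthonormal basis consisting of $1$ and real functions $\varphi_u$, indexed by the weight two newforms $u$ of level $q$, with $T_n\varphi_u=\sqrt n\lam_u(n)\varphi_u$.
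\item $L^2(\X_p)$ is the orthogonal sum of the constants, the old space spanned by the functions $\varphi_u(E)$ and $\varphi_u(E/D)$, and a new space. The new space has an analogous orthonormal basis $\varphi_h$, indexed by the newforms of level $pq$.
\item The involution $\iota(E,D)=(E/D,E[p]/D)$ acts on $\varphi_h$ by the Atkin--Lehner eigenvalue at $p$. For $h\in\F$ this eigenvalue is $\kappa\eta_h$.
\end{itemize}
We write $(\cdot,\cdot)$ for inner products. Define $\Psi(E,D)=\varphi_f(E)\varphi_g(E/D)$ on $\X_p$, and let $\mu_h=(\Psi,\varphi_h)^2$.

\begin{lemma}\label{lem:ichino}
We have $\mu_h=0$ for $h\notin\F$. There is a constant $c(f,g)>0$ such that, uniformly for $h\in\F$,
\[
\omega_hL(\hf,f\times g\times h)=(c(f,g)+O(1/p))\,\mu_h.
\]
\end{lemma}

\begin{proof}
Ichino's formula \cite[Theorem 1.1]{Ichino} expresses $\mu_h$ as a positive constant times
\[
\frac{L(\hf,f\times g\times h)}{L(1,\sym^2f)L(1,\sym^2g)L(1,\sym^2h)}\,\mathcal I_\infty\mathcal I_q\mathcal I_p.
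\]
Here $\mathcal I_v$ is the integral of the product of the three local matrix coefficients, normalized by local $L$-factors. At $\infty$ and $q$ the representations are characters of compact groups. Hence $\mathcal I_\infty\mathcal I_q$ is a positive constant for $h\in\F$ and is zero otherwise.

At $p$ the normalizing factors are $1+O(1/p)$. The integral is a sum over the oriented edges of the Bruhat--Tits tree, each with mass $1/(p+1)$. The base edge contributes $1$, and its reverse contributes $O(1/p)$. There are $O(p^n)$ oriented edges at distance $n\ge1$ from the base edge. On each of these the Steinberg coefficient has modulus $p^{-n}$, and the product of the two tempered spherical functions is $O(n^2p^{-n})$. Thus $\mathcal I_p=p^{-1}(1+O(1/p))$.

Finally, $\omega_h$ is a constant multiple of $(1+O(1/p))/(pL(1,\sym^2h))$.
\end{proof}

Let $t_f(m)$ be the eigenvalue of $T_m^*$ on $\varphi_f$, so that $t_f(\ell^k)=\ell^{k/2}\lam_f^*(\ell^k)$. For $(m,q)=1$ define the multiplicative function
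\[
\Lambda_{f,g}(m)=\frac1{\sqrt m}\sum_{d^2\mid m}\frac{t_f(m/d^2)t_g(m/d^2)}{\psi(m/d^2)}.
\]

\begin{lemma}\label{lem:twisted}
For $(m,pq)=1$,
\[
\sum_{h}\mu_h\lam_h(m)=\Lambda_{f,g}(m)+O\Big(d(m)\sqrt{\frac mp}\Big),\qquad
\sum_{h}\mu_h\eta_h\lam_h(m)\ll d(m)\sqrt{\frac mp}.
\]
\end{lemma}

\begin{proof}
On $\X_m$ put $G_{uu'}(E,D)=\varphi_u(E)\varphi_{u'}(E/D)$. These functions are bounded uniformly in $m$. The mean of $G_{uu'}$ is $1_{u=u'}t_u(m)/\psi(m)$.

Choose $E$, and then independent cyclic subgroups $D'$ and $D$ of orders $p$ and $m$. The quantity $(T_m^*\Psi,\Psi)/\psi(m)$ is the mean of
\[
\varphi_f(E)\,\varphi_g(E/D')\,\varphi_f(E/D)\,\varphi_g(E/(D+D')).
\]
Averaging first over $D'$ shows that
\[
(T_m^*\Psi,\Psi)=\frac{\psi(m)}{p+1}(G_{ff},T_pG_{gg})=\frac{t_f(m)t_g(m)}{\psi(m)}+O\Big(\frac{\psi(m)}{\sqrt p}\Big).
\]
Since $\Psi\circ\iota(E,D')=\varphi_f(E/D')\varphi_g(E)$, the same argument gives
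\[
(T_m^*\Psi,\Psi\circ\iota)=\frac{\psi(m)}{p+1}(G_{gf},T_pG_{fg})\ll\frac{\psi(m)}{\sqrt p}.
\]

It remains to remove the forms that are not new. The function $\Psi$ has mean zero. Its inner products with $\varphi_u(E)$ and $\varphi_u(E/D')$ are $O(p^{-1/2})$, and the Gram matrix of these finitely many functions is $I+O(p^{-1/2})$. So the old component of $\Psi$ has squared norm $O(1/p)$. Passing from $T_m^*$ to $T_m/\sqrt m$ and expanding spectrally proves the lemma.
\end{proof}

\begin{prop}\label{prop:short}
For fixed $a$, as $p\to\infty$ we have $\sum_h\mu_h\to1$ and $\sum_h\mu_h(1+\eta_h)S\to\mathfrak a$. Moreover $\mathfrak a>0$.
\end{prop}

\begin{proof}
The first claim is Lemma \ref{lem:twisted} with $m=1$. Extend $\Lambda_{f,g}$ multiplicatively by $\Lambda_{f,g}(q^k)=(\kappa/\sqrt q)^k$. As $V(me^{2H})\le\exp(-me^H/M)$, the same lemma gives
\[
\sum_h\mu_h(1+\eta_h)S=\sum_m\frac{\Lambda_{f,g}(m)}{\sqrt m}V(me^{2H})+O(p^{-\theta_a}\log p).
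\]
We have $\Lambda_{f,g}(m)\ll m^{-1/2+\ve}$ and $\Lambda_{f,g}(\ell)=b(\ell)\sqrt\ell/(\ell+1)$. Thus $\sum\Lambda_{f,g}(m)m^{-1/2-s}$ equals $L(1+s,f\times g)$ times an Euler product that converges absolutely for $\operatorname{Re}s>-\hf$. By Perron's formula the series converges at $s=0$. Since $\sum b(\ell)/\ell$ converges, its value is the Euler product $\mathfrak a$. The weight $V(me^{2H})$ is decreasing in $m$ and tends to $1$ for each fixed $m$, so the second claim follows by partial summation.

For fixed $\ell\neq q$, Lemma \ref{lem:twisted} shows that $\sum_h\mu_h\delta_{\lam_h(\ell)}$ converges weakly to a probability measure on $[-2,2]$. The factor of $\mathfrak a$ at $\ell$ is the integral of $(1-x/\sqrt\ell+1/\ell)^{-1}$ against this measure, so it is positive. It is also $1+b(\ell)/\ell+O(\ell^{-3/2})$. Hence $\mathfrak a>0$.
\end{proof}

\section{The window over bad forms}\label{sec:bad}

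Define a measure and a function on $\F$ by
\[
\nu_j(h)=\frac{\omega_h1_{\G_j}(h)e^{Q_j^+}}{(\log x_j\log y_j)^{1/2}},\qquad
U_j=W(\log y_j)^{1/2}\exp\Big(-\sum_{\ell\le y_j}\frac{X_\ell}{\sqrt\ell}\Big).
\]
Lemma \ref{lem:chandee} gives
\begin{equation}\label{eq:decomp}
\big\langle|L(\hf,f\times g\times h)\,W|\big\rangle\le\sum_{j=0}^Je^{C/\theta_j}\int_{\B_j}|U_j|\,d\nu_j.
\end{equation}
Put $\rho_j=(\log y_j/\log x_j)^{1/2}\le1$. If $\Theta\ge0$ and $\|\Theta\|_*\le p^{1/10}$, then Lemma \ref{lem:transfer} gives
\begin{equation}\label{eq:Utransfer}
\int U_j^2\,\Theta\,d\nu_j=\rho_j\big\langle1_{\G_j}e^{Q_j^-}W^2\Theta\big\rangle\ll\rho_j\E[N_j^-W^2\Theta]+p^{-1/5}.
\end{equation}

Let $z=x_c$ with $0\le c\le a$. Write $F(s)=\sum_mX(m)m^{-1/2-s}$, over $m$ composed of primes less than $p$. Factor this finite Euler product as $F_z(s)F^z(s)$, according as the primes are at most $z$ or greater than $z$.

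We first record the mean values that we need. Suppose the law of $X_\ell$ is weighted by $\exp(\alpha X(\ell)/\sqrt\ell+\beta X(\ell^2)/\ell)$, with $\alpha,\beta$ real and bounded. The total mass is $1+\alpha^2/2\ell+O(\ell^{-3/2})$. After normalizing, $X(\ell)$ has mean $\alpha/\sqrt\ell+O(1/\ell)$ and $X(\ell^2)$ has mean $O(\ell^{-1/2})$. Thus the Euler factor $F_{(\ell)}$ satisfies
\begin{equation}\label{eq:local}
\E_{\alpha,\beta}\big[F_{(\ell)}(it)F_{(\ell)}(-it')\big]=1+\frac{\ell^{-i(t-t')}+\alpha(\ell^{-it}+\ell^{it'})}{\ell}+O(\ell^{-3/2}).
\end{equation}

\begin{lemma}\label{lem:means}
We have $\E N_j^+\ll(\log x_j\log y_j)^{1/2}$. For $\tau\in\R$ and $0\le\sigma\le1/\log z$,
\[
\rho_j\E\big[N_j^-|F_z(-\sigma+i\tau/H)|^2\big]\ll(1+|\tau|)^C\frac{\log z}{\log y_j}.
\]
\end{lemma}

\begin{proof}
Put $t=\tau/H$ and $\alpha_\ell^\pm=w_j(\ell)b(\ell)\pm1_{\ell\le y_j}$. By \eqref{eq:var} and \eqref{eq:cancel},
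\[
\E e^{Q_j^\pm}\asymp\exp\Big(\sum_\ell\frac{(\alpha_\ell^\pm)^2}{2\ell}\Big)\asymp(\log x_j\log y_j)^{1/2}.
\]
By \eqref{eq:local}, inserting $|F_z(-\sigma+it)|^2$ multiplies $\E e^{Q_j^-}$ by
\[
\exp\Big(\sum_{\ell\le z}\frac{1+2\alpha_\ell^-\cos(t\log\ell)}{\ell}+O(1)\Big).
\]
The shift $\sigma$ is absorbed in the $O(1)$ because $\ell^\sigma=1+O(\log\ell/\log z)$. Mertens' estimates give
\[
\sum_{\ell\le y_j}\frac{1-\cos(t\log\ell)}{\ell}\ll\log(2+|\tau|).
\]
Together with \eqref{eq:cancel}, this bounds the multiplier by $O((1+|\tau|)^C\log z/(\log y_j)^2)$. Both claims follow with $e^{Q_j^\pm}$ in place of $N_j^\pm$.

Now expand the product \eqref{eq:N}. Replacing $Q^\pm_{j,i}$ by $3Q^\pm_{j,i}$ or $-3Q^\pm_{j,i}$ changes the exponents above by $O(\sum_{\ell\in I_i}1/\ell)$. This is $O(1)$ for $i<J$ and $O(\log\log\log p)$ for $i=J$. Each replacement carries a weight $e^{-K_i}$, so the full expansion changes the bounds by a factor $O(1)$.
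\end{proof}

The next lemma removes the primes greater than $z$. It adapts the conditioning and Plancherel argument of \cite{HarperLow}.

\begin{lemma}\label{lem:condition}
Let $A>0$, and let $\Theta\ge0$ depend only on the $X_\ell$ with $\ell\le z$. Then
\[
\E[N_j^-W^2\Theta]\ll_A\E[N_j^-\V_z\Theta],
\]
where
\[
\V_z=\int_\R\Big(\frac H{\log z}\Big|F_z\Big(\frac{i\tau}H\Big)\Big|^2+e^{-1/(2\theta_c)}\Big|F_z\Big(-\frac1{\log z}+\frac{i\tau}H\Big)\Big|^2\Big)\frac{d\tau}{(1+|\tau|)^A}.
\]
\end{lemma}

\begin{proof}
The Mellin transform of $v$ is
\[
\tilde v(s)=\Gamma(s)(1-e^{-2Hs})M^s\int\phi(u)e^{Hus}\,du.
\]
It is holomorphic for $\operatorname{Re}s>-1$. For $|\operatorname{Re}s|\le1/H$ and every $A$, it satisfies
\begin{equation}\label{eq:kernel}
\tilde v(s)\ll_AM^{\operatorname{Re}s}H(1+H|\operatorname{Im}s|)^{-A}.
\end{equation}
We have $W=\frac1{2\pi}\int\tilde v(it)F_z(it)F^z(it)\,dt$.

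Fix the $X_\ell$ with $\ell\le z$, and first suppose that the remaining variables are unweighted. By orthonormality, the conditional mean of $W^2$ is
\[
\sum_r\frac{|B(\log r)|^2}{r},\qquad B(u)=\frac1{2\pi}\int\tilde v(it)F_z(it)e^{-itu}\,dt,
\]
where $r$ is composed of primes in $(z,p)$. The upper bound sieve shows that the sum of $1/r$ over $r>1$ with $n\le\log r<n+1$ is $O(1/\log z)$. Also $\sup_{[n,n+1]}|B|^2\ll\int_n^{n+1}(|B|^2+|B'|^2)$. By Plancherel's theorem, the terms $r>1$ contribute
\begin{equation}\label{eq:planch}
\ll\frac1{\log z}\int|\tilde v(it)F_z(it)|^2(1+t^2)^2\,dt.
\end{equation}
By \eqref{eq:kernel}, this is bounded by the first part of $\V_z$. For $r=1$, move the integral defining $B(0)$ to $\operatorname{Re}s=-1/\log z$. Since $M^{-2/\log z}\le e^{-1/(2\theta_c)}$, the bound \eqref{eq:kernel} and the Cauchy--Schwarz inequality give the second part of $\V_z$.

Now include the factors of $N_j^-$ with $i<c$, if there are any. Their product is a positive linear combination of product weights of the type in \eqref{eq:local}. In each such weight $\alpha_\ell=s_iw_j(\ell)b(\ell)$ for $\ell\in I_i$, with $s_i\in\{1,3,-3\}$. Note that $\sum_{z<\ell<p}1/\ell\ll_a1$. By \eqref{eq:local} and \eqref{eq:cancel}, the normalized weight changes the mean of $F^z(it)F^z(-it')$ by
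\[
O_a\big((1+|t|)(1+|t'|)z^{-1/3}\big).
\]
The conditional mean of $W^2$ therefore changes by
\[
O_a\Big(z^{-1/3}\Big(\int|\tilde v(it)F_z(it)|(1+|t|)\,dt\Big)^2\Big).
\]
For large $p$ this is absorbed in \eqref{eq:planch}, by the Cauchy--Schwarz inequality. Since $\V_z\Theta$ is independent of the primes greater than $z$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:bad}
Uniformly for $0\le j\le J$, we have $\nu_j(\F)\ll1$ and $\int U_j^2\,d\nu_j\ll1/\theta_j$. For $j\ge1$,
\[
\nu_j(\B_j)\ll\exp\Big(-\frac{\log(1/\theta_j)}{200\,\theta_j}\Big)+p^{-1/5}.
\]
\end{prop}

\begin{proof}
The first bound follows from Lemmas \ref{lem:transfer} and \ref{lem:means}. For the second, use \eqref{eq:Utransfer} with $\Theta=1$, and then Lemmas \ref{lem:condition} and \ref{lem:means} with $z=y$. The result is $O(H/\log y_j)=O(1/\theta_j)$.

For the third, let $r=\lfloor1/(10\theta_{j-1})\rfloor$ and
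\[
\Phi=\sum_\pm\sum_{k\le j-1}\big(Q^\pm_{k,j-1}/K_{j-1}\big)^{2r}.
\]
Then $\Phi\ge1$ on $\B_j$ and $\|\Phi\|_*\le p^{1/2}$, and $\Phi$ is independent of $N_j^+$. Each $Q^\pm_{k,j-1}$ is a sum over $\ell\in I_{j-1}$ of independent variables of mean zero and size $O(\ell^{-1/2})$. By Hoeffding's inequality its $2r$-th moment is at most $(Cr)^r$. Hence $\E\Phi\le2j(C\theta_{j-1}^{1/2})^r$. As $r\ge1/(55\theta_j)$, Lemmas \ref{lem:transfer} and \ref{lem:means} give the claim.
\end{proof}

We have $1/\theta_J\ll\log p/\log\log p$, so $e^{C/\theta_J}=p^{o(1)}$. The Cauchy--Schwarz inequality and Proposition \ref{prop:bad} now show that
\begin{equation}\label{eq:tail}
\lim_{j_0\to\infty}\ \sup_a\ \limsup_{p\to\infty}\sum_{j_0<j\le J}e^{C/\theta_j}\int_{\B_j}|U_j|\,d\nu_j=0.
\end{equation}

\section{The window over good forms}\label{sec:good}

It remains to show that each fixed term of \eqref{eq:decomp} is small. We begin with a Gaussian barrier estimate.

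Fix $\ve\in(0,\frac14)$ and an integer $k$ with $2^{-k}\le\ve/2$. Let $\Delta$ be a large integer, and put $D_n=\Delta^n$ for $1\le n\le k$. Let $\mathcal T_n$ be the set of multiples of $e^{-D_n}$ in $[\ve,1+1/\ve]$. Define
\[
\Sigma_D(\xi,\xi')=4\int_1^{e^D}\cos(\xi u)\cos(\xi'u)\,\frac{du}u.
\]
We consider vectors $(Z_{n,\xi})$ indexed by $1\le n\le k$ and $\xi\in\mathcal T_n$. Let $\gamma$ be the centred Gaussian measure for which $Z_{n,\xi}$ and $Z_{n',\xi'}$ have covariance $\Sigma_{\min(D_n,D_{n'})}(\xi,\xi')$. For $\tau\in\R$, let $\gamma_\tau$ have the same covariances and means $\Sigma_{D_n}(\xi,\tau)$. For $e\in\{-1,0,1\}$ put
\[
\A_e=\{Z:Z_{n,\xi}\le2D_n+D_n^{1/3}+e\text{ for all }n\text{ and }\xi\}.
\]

\begin{lemma}\label{lem:barrier}
If $\Delta$ is large enough in terms of $\ve$ and $k$, then $\gamma(\A_{-1}^c)\le\ve$, and $\gamma_\tau(\A_1)\le\ve$ whenever $\ve\le|\tau|\le1/\ve$.
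\end{lemma}

\begin{proof}
If $\xi,\xi'\ge\ve$ and $|\xi-\xi'|\le2e^{-D}$, then
\begin{equation}\label{eq:cov}
\Sigma_D(\xi,\xi')=2\int_1^{e^D}\big(\cos((\xi-\xi')u)+\cos((\xi+\xi')u)\big)\frac{du}u=2D+O_\ve(1).
\end{equation}
So $\exp(Z_{n,\xi})$ has mean $O_\ve(e^{D_n})$ under $\gamma$. Since $|\mathcal T_n|\ll_\ve e^{D_n}$, Markov's inequality and a union bound give
\[
\gamma(\A_{-1}^c)\ll_\ve\sum_n\exp(-D_n^{1/3}).
\]
This tends to zero as $\Delta\to\infty$.

Given $\tau$, choose $\xi_n\in\mathcal T_n$ within $e^{-D_n}$ of $|\tau|$, and put $Y_n=(Z_{n,\xi_n}-2D_n)/\sqrt{2D_n}$. By \eqref{eq:cov}, under $\gamma_\tau$ the vector $(Y_n)$ tends to a standard Gaussian vector in $\R^k$ as $\Delta\to\infty$, uniformly in $\tau$. On $\A_1$ each $Y_n$ is at most $2D_n^{-1/6}$. Hence $\gamma_\tau(\A_1)\le2^{-k}+o(1)$.
\end{proof}

\begin{prop}\label{prop:good}
For every fixed $j$,
\[
\lim_{a\to\infty}\limsup_{p\to\infty}\int|U_j|\,d\nu_j=0.
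\]
\end{prop}

\begin{proof}
Fix $\ve$, $k$, and $\Delta$ as in Lemma \ref{lem:barrier}. The means of $\gamma_\tau$ are bounded uniformly in $\tau$. By Lemma \ref{lem:poly} there are polynomials $\Pi\ge1_{\A_0}$ and $\Pi'\ge1_{\A_0^c}$ with
\begin{equation}\label{eq:Pi}
\int\Pi'\,d\gamma\le2\ve,\qquad\int\Pi\,d\gamma_\tau\le\gamma_\tau(\A_1)+\ve\quad(\tau\in\R).
\end{equation}
None of these choices depends on $a$ or $p$.

Take $a>j+D_k$, and put $c=a-D_k$ and $z=x_c$. Then $y_j=y$ and $\log z=e^{D_k}H$. Define a vector $Z$ by
\[
Z_{n,\xi}=2\sum_{y<\ell\le x_{a-D_n}}\frac{X_\ell}{\sqrt\ell}\cos\Big(\frac{\xi\log\ell}H\Big).
\]
The norms $\|\Pi(Z)\|_*$ and $\|\Pi'(Z)\|_*$ are at most a fixed power of $z$. They are therefore at most $p^{1/10}$ once $a$ is large.

We claim that the following hold as $p\to\infty$, with convergence of all moments.
\begin{enumerate}
\item[(i)] Under the probability measure with density proportional to $N_j^+$, the law of $Z$ tends to $\gamma$.
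\item[(ii)] Under the probability measure with density proportional to $N_j^-|F_z(i\tau/H)|^2$, the law of $Z$ tends to $\gamma_\tau$.
\end{enumerate}
On the primes in $(y,z]$, each of these measures is a mixture of boundedly many product measures. In each component $X_\ell$ is weighted by $\exp(\alpha_\ell X_\ell/\sqrt\ell+O(1/\ell))$. In case (i) we have $\alpha_\ell=s_iw_j(\ell)b(\ell)$ on $I_i$, with $s_i\in\{1,3,-3\}$. In case (ii) we must add $2\cos(\tau\log\ell/H)$ to this. For bounded real $u_\ell$, the mean of $\exp(\sum_{y<\ell\le z}u_\ell X_\ell/\sqrt\ell)$ in such a component is
\begin{equation}\label{eq:mgf}
\exp\Big(\sum_{y<\ell\le z}\frac{\alpha_\ell u_\ell+u_\ell^2/2}{\ell}+O(y^{-1/2})\Big).
\end{equation}
Apply this to a fixed linear combination of the $Z_{n,\xi}$. The terms involving $b(\ell)$ tend to zero by \eqref{eq:cancel}. By Mertens' estimates, the other sums tend to the integrals defining the covariances and means of $\gamma$ and $\gamma_\tau$. This proves (i) and (ii).

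The same calculation shows that, under the density proportional to $N_j^-|F_z(-\sigma+i\tau/H)|^2$ with $0\le\sigma\le1/\log z$, the mean of $\Pi(Z)$ is bounded uniformly in $a$, $p$, $\sigma$, and $\tau$. This bound may depend on $\Pi$ and $D_k$.

By Lemmas \ref{lem:transfer} and \ref{lem:means}, claim (i), and \eqref{eq:Pi},
\begin{equation}\label{eq:atypical}
\limsup_{p\to\infty}\nu_j(Z\notin\A_0)\ll\int\Pi'\,d\gamma\ll\ve.
\end{equation}
Next apply \eqref{eq:Utransfer} and Lemma \ref{lem:condition} with $\Theta=\Pi(Z)$ and $A$ sufficiently large. Lemma \ref{lem:means}, claim (ii), and dominated convergence give
\[
\limsup_{p\to\infty}\int_{Z\in\A_0}U_j^2\,d\nu_j\ll\int_\R\Big(\int\Pi\,d\gamma_\tau\Big)\frac{d\tau}{(1+|\tau|)^2}+O_{\Pi,D_k}\big(e^{-1/(2\theta_c)}\big).
\]
By \eqref{eq:Pi} and Lemma \ref{lem:barrier}, the inner integral is at most $2\ve$ for $\ve\le|\tau|\le1/\ve$, and it is at most $2$ for every $\tau$. The last term tends to zero as $a\to\infty$. Thus, for large $a$,
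\begin{equation}\label{eq:typical}
\limsup_{p\to\infty}\int_{Z\in\A_0}U_j^2\,d\nu_j\ll\ve.
\end{equation}

Finally, the Cauchy--Schwarz inequality gives
\[
\int|U_j|\,d\nu_j\le\nu_j(\F)^{1/2}\Big(\int_{Z\in\A_0}U_j^2\,d\nu_j\Big)^{1/2}+\nu_j(Z\notin\A_0)^{1/2}\Big(\int U_j^2\,d\nu_j\Big)^{1/2}.
\]
By Proposition \ref{prop:bad}, \eqref{eq:atypical}, and \eqref{eq:typical}, the upper limit of the right side as $p\to\infty$ is $O(\sqrt{\ve/\theta_j})$ for all large $a$. Since $\ve$ is arbitrary, the proposition follows.
\end{proof}

Combining \eqref{eq:decomp}, \eqref{eq:tail}, and Proposition \ref{prop:good} proves \eqref{eq:goal}. By Lemma \ref{lem:ichino}, it follows that
\[
\lim_{a\to\infty}\limsup_{p\to\infty}\sum_h\mu_h|W|=0.
\]
The sum $\sum_h\mu_hL(\hf,h)$ does not depend on $a$, so \eqref{eq:split} and Proposition \ref{prop:short} show that it tends to $\mathfrak a$. Also $\sum_h\mu_h\to1$. Lemma \ref{lem:ichino} converts these into the two limits in Theorem \ref{thm:main}, its error term being negligible by the convexity bound for $L(\hf,h)$. \qed

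\begin{thebibliography}{99}

\bibitem{BK} V. Blomer and R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. 168 (2019).

\bibitem{Chandee} V. Chandee, \emph{Explicit upper bounds for $L$-functions on the critical line}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein, and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

\bibitem{Curran} M. J. Curran, \emph{Correlations of the Riemann zeta function}, Mathematika 70 (2024).

\bibitem{GK} B. H. Gross and S. S. Kudla, \emph{Heights and the central critical values of triple product $L$-functions}, Compositio Math. 81 (1992).

\bibitem{Harper} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem{HarperLow} A. J. Harper, \emph{Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos}, Forum Math. Pi 8 (2020).

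\bibitem{HarperTyp} A. J. Harper, \emph{The typical size of character and zeta sums is $o(\sqrt x)$}, arXiv:2301.04390.

\bibitem{HRS} W. Heap, M. Radziwi{\l}{\l}, and K. Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. 70 (2019).

\bibitem{Ichino} A. Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. 145 (2008).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{Khan} R. Khan, \emph{Simultaneous non-vanishing of $GL(3)\times GL(2)$ and $GL(2)$ $L$-functions}, Math. Proc. Cambridge Philos. Soc. 152 (2012).

\bibitem{KY} E. M. K{\i}ral and M. P. Young, \emph{The fifth moment of modular $L$-functions}, J. Eur. Math. Soc. 23 (2021).

\bibitem{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024).

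\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem{Mixed} \emph{Mixed moment of quadratic twists of modular $L$-functions}, preprint, arXiv:2612.45154.

\bibitem{Prasad} D. Prasad, \emph{Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).

\bibitem{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$}, Ann. of Math. 152 (2000).

\bibitem{Sound} K. Soundararajan, \emph{Moments of the Riemann zeta function}, Ann. of Math. 170 (2009).

\bibitem{SY} K. Soundararajan and M. P. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. 12 (2010).

\bibitem{Zach} R. Zacharias, \emph{Periods and reciprocity II}, arXiv:1912.01512.

\end{thebibliography}

\end{document}
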